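\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\be}{\mathbf e}
\newcommand{\cS}{\mathcal S}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cF}{\mathcal F}
\newcommand{\Pe}{\mathrm{Pe}}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Passive tracer in Gaussian flows]{Diffusivity of a passive tracer in incompressible Gaussian flows}
\author{Claude}
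\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine when a Brownian particle carried by a stationary, spatially ergodic, incompressible Gaussian flow on $\R^d$, $d\ge2$, moves diffusively. For steady flows the classical sufficient condition, finiteness of the P\'eclet integral (the $H_{-1}$ condition), is shown to be necessary: if it fails, then $\bE|X_t|^2/t\to\infty$. No isotropy, scaling or smallness is assumed. For time-dependent flows we prove a necessary condition and a sufficient condition, neither of which requires the Markov property. When the time correlations are monotone or have the usual scaling form, both reduce to the finiteness of a Kubo integral.
\end{abstract}

\maketitle

\section{Introduction}

Let $d\ge2$. We study the long time behaviour of the solution of
\begin{equation}\label{sde}
dX_t=V(t,X_t)\,dt+\sqrt2\,dB_t,\qquad X_0=0,
\end{equation}
where $B$ is a Brownian motion in $\R^d$ and $V$ is an independent, centered, stationary, divergence-free Gaussian vector field on $\R^{1+d}$. Any other positive molecular diffusivity reduces to this case by a time change. For $p=(\tau,\xi)\in\R\times\R^d$ put $e_p(t,x):=e^{i(\tau t+\xi\cdot x)}$. The covariance of $V$ is
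\begin{equation}\label{cov}
R(t,x):=\EE[V(t,x)V(0,0)^T]=\int e_p(t,x)\Gamma(p)\,\mu(dp)
=\int e^{i\xi\cdot x}r_\xi(t)\,m(d\xi).
\end{equation}
Here $\mu$ is a finite measure, $m$ is its $\xi$-marginal, and $\Gamma(p)$ is a nonnegative Hermitian matrix of trace one with $\Gamma(p)\xi=0$. The matrix $r_\xi(t)$, obtained by disintegrating $\mu$, is the time correlation of the mode $\xi$. We always assume that
\begin{equation}\label{standing}
\int|p|^{\ep}\mu(dp)<\infty\ \text{ for some }\ep>0,
\qquad\text{and}\qquad m\text{ has no atoms}.
\end{equation}
The first condition makes $V$ locally H\"older continuous. The second says that $V$ is ergodic under spatial translations.

We write $P^\om$ for the law of $X$ in a fixed realization $\om$ of the flow, and $\bP$ for the joint law of the flow and the particle. We call $X$ \emph{tight} if the laws of $X_t/\sqrt t$, $t\ge1$, under $\bP$ form a tight family. We call $X$ \emph{diffusive} if there is a deterministic positive definite matrix $\mathbf a$ such that $t^{-1}\bE[X_tX_t^T]\to\mathbf a$ and the $P^\om$-law of $(\ep X_{t/\ep^2})_{t\ge0}$ converges weakly, in probability with respect to $\om$, to that of a Brownian motion with covariance $\mathbf a$.

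For a steady flow, that is, one independent of $t$, it is classical that $X$ is diffusive if the P\'eclet integral
\begin{equation}\label{Pe}
\Pe:=\int|\xi|^{-2}\,m(d\xi)
\end{equation}
is finite; see \cite{Oel,AM,FP,FK97}, and \cite{KT} for random walks. Superdiffusion is expected when $\Pe=\infty$. T\'oth \cite{Toth} points out in his survey that no general statement of this kind is available and that only particular cases have been treated. These include shear flows \cite{AM,FP}, Gaussian fields with power-law spectra \cite{KO02}, certain isotropic flows without molecular diffusion \cite{KN}, and the curl of the planar Gaussian free field \cite{TV,CHT,CMOW}. Precise asymptotics are now known for critically correlated flows \cite{ABK1} and for self-similar flows with a small Hurst exponent \cite{ABK2}. All of these results rely on a symmetry or a scaling structure of the field.

For time-dependent flows, decorrelation in time can make $X$ diffusive even though $\Pe=\infty$. Results of this type have been proved for Gaussian fields with a finite range of dependence in time \cite{KP}, for mixing Markovian fields \cite{CX,FK99}, and for Ornstein--Uhlenbeck flows under spectral conditions \cite{FK02,FK02b,KO03}; see also \cite{KO01,KLO}. Superdiffusive bounds for Ornstein--Uhlenbeck flows with power-law spectra are given in \cite{KO02,FW}.

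Our two main results treat steady and time-dependent flows in turn. The first gives the missing general statement for Gaussian fields.

\begin{theorem}\label{T1}
Suppose that $V$ is steady.
\begin{enumerate}
\item[\rm(i)] If $\Pe<\infty$, then $X$ is diffusive.
\item[\rm(ii)] If $\Pe=\infty$, then
\begin{equation}\label{super1}
\lim_{t\to\infty}t^{-1}\bE|X_t|^2=\infty,
\end{equation}
and for every $K>0$,
\begin{equation}\label{super2}
\lim_{T\to\infty}\frac1T\int_0^T\bP\big(|X_t|\le K\sqrt t\big)\,dt=0 .
\end{equation}
\end{enumerate}
\end{theorem}

\begin{remark}
Part (i) is the known result quoted above. In part (ii) the measure $m$ may be singular, anisotropic or lacunary, and \eqref{Pe} may diverge arbitrarily slowly. By \eqref{super2}, the growth in \eqref{super1} is not merely an effect of rare trajectories.
\end{remark}

For time-dependent flows we use the Kubo integral
\[
\cK:=\int\frac{|\xi|^2}{\tau^2+|\xi|^4}\,\mu(dp)
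\]
and the following two classes of time correlations.
\begin{enumerate}
\item[(M)] For $m$-a.e.\ $\xi$, the matrix $r_\xi(t)$ is Hermitian, nonnegative and nonincreasing in $t\ge0$.
\item[(S)] $r_\xi(t)=\phi(\varrho(\xi)t)\,r_\xi(0)$, where $\varrho\ge0$ is an arbitrary even Borel function and $\phi\in L^1(\R)$ is a real continuous covariance function with $\int\phi>0$.
\end{enumerate}
Both classes contain the steady flows and the Ornstein--Uhlenbeck flows $r_\xi(t)=e^{-\varrho(\xi)|t|}r_\xi(0)$. Class (M) also allows long memory.

\begin{theorem}\label{T2}
Let $V$ be steady or time-dependent.
\begin{enumerate}
\item[\rm(i)] Suppose that $R=R_1+R_2$, where $R_1$ and $R_2$ are covariance functions, the P\'eclet integral of $R_1$ is finite, and
\begin{equation}\label{taylor}
\int_0^\infty\sup_{x}|R_2(t,x)|\,dt<\infty .
\end{equation}
Then $X$ is diffusive.
\item[\rm(ii)] If $X$ is tight, then
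\begin{equation}\label{slow}
\int_{\{|\tau|\le|\xi|^2\}}|\xi|^{-2}\,\mu(dp)<\infty .
\end{equation}
\item[\rm(iii)] Suppose that {\rm(M)} or {\rm(S)} holds. Then
\[
\cK<\infty\iff X\text{ is diffusive}\iff\sup_{t\ge1}\frac{\bE|X_t|^2}{t}<\infty\iff X\text{ is tight}.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
\begin{enumerate}
\item[(i)] Under (M) we have $\cK=\int_0^\infty\bE\tr R(t,\sqrt2B_t)\,dt$. So the velocity correlation along a free Brownian path decides diffusivity, whatever the strength of the flow.
\item[(ii)] The choice $R_1=0$ shows that integrable time correlations suffice. The flow need not be Markovian or finitely dependent, and no rate of spatial decay is required.
\item[(iii)] In (S) take $m(d\xi)=|\xi|^{2-2\alpha-d}1_{\{|\xi|<1\}}d\xi$ and $\varrho(\xi)=|\xi|^{2\beta}$, with $\alpha<1$ and $\beta\ge0$. Then $X$ is diffusive exactly when $\alpha+\min\{\beta,1\}<1$. This is the diffusive region of the phase diagram proposed in \cite{Fan}. For positive molecular diffusivity the theorem establishes it for every admissible $\phi$, and shows that its boundary is not diffusive.
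\item[(iv)] Some restriction on the time correlations is needed in Theorem \ref{T2}(iii). Let $d=2$ and $V(t,x)=(0,v(x_1+t))$, where $v$ has spectral density $|k|^{-1/2}1_{\{|k|<1\}}$. Then $\cK<\infty$. Given $B$, the second coordinate of $X_t$ is Gaussian with variance
\[
\int_{-1}^1\Big|\int_0^te^{ik(s+\sqrt2B^1_s)}ds\Big|^2|k|^{-1/2}dk .
\]
On $\{\sqrt2\sup_{s\le t}|B^1_s|\le t\}$ the range $|k|\le1/(2t)$ contributes at least $ct^{3/2}$. Hence $X$ is not tight.
\end{enumerate}
\end{remark}

We do not address rates of superdiffusion or the case of zero molecular diffusivity.

To prove necessity we construct harmonic coordinates from tightness and project their gradient on the first Wiener chaos. The kernel of this projection is the mean response to a plane wave perturbation of the flow. We show that its size is at least $c/|\xi|$ when $|\tau|\le|\xi|^2$ and $\xi$ is small. A lower bound by a single chaos is also used in \cite{CH} to obtain necessary conditions for the parabolic Anderson equation. To prove sufficiency we bound the resolvent energy by a Gaussian integration by parts of Furutsu--Novikov type \cite{Nov}. We then follow the martingale approximation of Kipnis and Varadhan \cite{KV}. The reduction of that approximation to a Liouville theorem is the idea of the relaxed sector condition \cite{HTV,KT}.

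Section \ref{S2} collects the facts we need about the environment process and its resolvents. Section \ref{S3} proves part (ii) of both theorems, and Section \ref{S4} proves the remaining parts. Constants $c,C>0$ may change from line to line.

\section{Preliminaries}\label{S2}

Let $\Omega$ be the space of pairs $\om=(U,W)$ of locally H\"older continuous divergence-free fields on $\R^{1+d}$ with at most linear growth. Under $\PP$, let $U$ and $W$ be independent centered stationary Gaussian fields with covariances $R_1$ and $R_2$, where $R_1+R_2=R$, and put $V=U+W$. Their spectral measures are dominated by $\mu$, so this is possible by \eqref{standing}. In Section \ref{S3} one may take $W=0$. We also write $U,W,V$ for the values at the origin. The shifts on $\Omega$ are denoted by $\theta_{t,x}$ and their generators by $\partial_t$ and $\nabla$. The $L^q$ norm is $\|\cdot\|_q$, and $\|\cdot\|:=\|\cdot\|_2$.

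We call $F$ \emph{smooth} if it is a finite sum of variables $\int\varphi(z)H\circ\theta_{-z}\,dz$ with $H$ bounded and $\varphi\in C_c^\infty(\R^{1+d})$. Smooth variables are dense in $L^q$ for $q<\infty$ and form a core for $\nabla$.

For a scalar or vector $F\in L^2$, write $F\circ\theta_{0,x}=\int e^{ik\cdot x}\mathsf E(dk)F$ by the spectral theorem, and let $\nu_F(dk):=\|\mathsf E(dk)F\|^2$. If $F$ is in the $n$-th Wiener chaos, $n\ge1$, then $\nu_F\ll m^{*n}$. Thus, by \eqref{standing},
\begin{equation}\label{atoms}
\nu_F(\{0\})=|\EE F|^2,\qquad\nu_F(\{k\})=0\quad\text{for }k\ne0 .
\end{equation}
For $p=(\tau,\xi)$ set
\[
F^p(t,x):=e_p(t,x)\,F\circ\theta_{t,x},\qquad\nabla_\xi:=\nabla+i\xi,\qquad
\|F\|_{-1,\xi}^2:=\int\frac{\nu_F(dk)}{|k+\xi|^2}.
\]
Then $\nabla(F^p)=(\nabla_\xi F)^p$. We omit $p$ and $\xi$ when they are zero. If $\Phi\in L^2(\Omega;\mathbb C^d)$ and $\Phi^p$ is curl-free in $x$, then $\mathsf E(dk)\Phi$ is parallel to $k+\xi$. So for $b\in\mathbb C^d$,
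\begin{equation}\label{curl}
\nu_{b\cdot\Phi}(dk)=\frac{|b\cdot(k+\xi)|^2}{|k+\xi|^2}\,\nu_\Phi(dk)\quad\text{on }\{k\ne-\xi\},
\end{equation}
where the dot product is bilinear. By \eqref{atoms} and the spectral theorem, the closure $\cG$ of the gradients of smooth variables is the space of curl-free fields with mean zero.

For each $\om$, equation \eqref{sde} with $X_0=x$ has a nonexplosive solution, unique in law. Its law and expectation are $P^\om_x$ and $E^\om_x$, and $E^\om:=E_0^\om$. The environment process $\om_t:=\theta_{t,X_t}\om$ is Markov.

\begin{lemma}\label{Lnash}
Under $P_x^\om$, the variable $X_t$ has a density bounded by $C_dt^{-d/2}$. Under $\bP$, the process $\om_t$ is stationary with law $\PP$.
\end{lemma}

\begin{proof}
For a smooth compactly supported divergence-free drift, the drift drops out of the energy identity. Nash's argument \cite{Nash} then gives the density bound. Lebesgue measure is invariant, so
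\begin{equation}\label{sub}
\int E_x^\om f(X_t)\,dx\le\int f\,dx\qquad(f\ge0).
\end{equation}
In general, mollify $V$, write $V_i=\sum_j\partial_jH_{ij}$ with
\[
H_{ij}(t,x)=\int_0^1s^{d-2}\big(x_jV_i(t,sx)-x_iV_j(t,sx)\big)ds,
\]
and cut off the antisymmetric matrix $H$. This produces drifts of the above kind that converge to $V$ locally uniformly. By Girsanov's theorem and nonexplosion, the laws on $C[0,t]$ converge in total variation. Hence the density bound and \eqref{sub} hold for $V$.

Let $0\le F\le1$ and let $\varphi$ be a probability density. Shift invariance and \eqref{sub} give
\[
\bE F(\om_t)=\EE\int E_x^\om\big[F(\theta_{t,X_t}\om)\varphi(X_t)\big]dx\le\EE F .
\]
The same inequality for $1-F$ gives equality.
\end{proof}

For $\la>0$ define a bounded operator on each $L^q(\Omega)$ by
\[
G^p_\la h(\om):=E^\om\int_0^\infty e^{-\la s}h^p(s,X_s)\,ds .
\]

\begin{lemma}\label{Lres}
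Let $h\in L^2$ and $u=G_\la^ph$. Then $\nabla u\in L^2$, and almost surely $(\la-\partial_t-\Delta-V\cdot\nabla)u^p=h^p$ in distributions. Moreover,
\begin{gather}
u^p(t,X_t)-u+\int_0^t(h^p-\la u^p)(s,X_s)\,ds=\sqrt2\int_0^t\nabla u^p(s,X_s)\cdot dB_s,\label{ito}\\
\la\|u\|^2+\|\nabla_\xi u\|^2=\operatorname{Re}\EE[h\bar u]\le\|h\|_{-1,\xi}^2 .\label{energy}
\end{gather}
If $p=0$ and $h\in L^4$ is real, then
\begin{equation}\label{energy4}
\la\|u\|_4^4+3\EE[u^2|\nabla u|^2]\le\EE[hu^3].
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $h$ is smooth. Then $u^p$ is bounded. By the approximation in Lemma \ref{Lnash} and interior Schauder estimates, it is a classical solution, and It\^o's formula gives \eqref{ito}. The left side of \eqref{ito} is bounded on bounded time intervals, so stationarity gives $\nabla_\xi u\in L^2$. Apply It\^o's formula to $|u^p|^2$ and, when $p=0$, to $u^4$, and take expectations. By stationarity we obtain the identity in \eqref{energy}, and \eqref{energy4} with equality.

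The identity in \eqref{energy} shows that $h\mapsto\nabla_\xi G^p_\la h$ is bounded in $L^2$. All assertions therefore extend by density, with Fatou's lemma for \eqref{energy4}. The inequality in \eqref{energy} follows from $|\EE[h\bar u]|\le\|h\|_{-1,\xi}\|\nabla_\xi u\|$.
\end{proof}

If $F\in L^2$ is invariant under the semigroup of $\om_t$, then $F=G_1F$. So $\nabla F=0$ by \eqref{energy}, and $F$ is constant by \eqref{atoms}. Thus $\om_t$ is ergodic.

The next lemma is the Gaussian integration by parts formula used in both halves of the paper.

\begin{lemma}\label{Libp}
Let $Z$ be a real variable in the first Wiener chaos. Let $h$ be either a constant or the integral of a component $W_j(0,\cdot)$ against a compactly supported probability measure. Put $u=G^p_\la h$ and
\begin{gather*}
g(t,x):=\EE[ZV(t,x)],\qquad c(t,x):=\EE[Z\,h\circ\theta_{t,x}],\\
D:=E^\om\int_0^\infty e^{-\la s}\big(e_pc+g\cdot\nabla u^p\big)(s,X_s)\,ds .
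\end{gather*}
Then $\EE[Zu^n]=n\EE[u^{n-1}D]$ for every integer $n\ge1$.
\end{lemma}

\begin{proof}
Let $\mathbf g:=\EE[Z\om]\in\Omega$ be the Cameron--Martin shift associated with $Z$. It is bounded, and it changes $V$ by $g$ and $h\circ\theta_{t,x}$ by $c(t,x)$. Put $N_s=2^{-1/2}\int_0^sg(r,X_r)\cdot dB_r$ and $L_s^\ep=\exp(\ep N_s-\ep^2\langle N\rangle_s/2)$. By Girsanov's theorem,
\[
u(\om+\ep\mathbf g)=E^\om\int_0^\infty e^{-\la s}(h^p+\ep e_pc)(s,X_s)L_s^\ep\,ds .
\]
Since $\langle N\rangle_s\le Cs$, we have $\|L_s^\ep-1-\ep N_s\|_q\le C_q\ep^2se^{C_q\ep^2s}$ for $q<\infty$. Also $h$ has all moments. Hence $u(\om+\ep\mathbf g)$ is differentiable at $\ep=0$ in every $L^q$, with derivative
\[
E^\om\int_0^\infty e^{-\la s}\big((e_pc)(s,X_s)+h^p(s,X_s)N_s\big)\,ds .
\]
By \eqref{ito} and integration by parts,
\[
\int_0^Te^{-\la s}h^p(s,X_s)\,ds=u-e^{-\la T}u^p(T,X_T)+\sqrt2\int_0^Te^{-\la s}\nabla u^p(s,X_s)\cdot dB_s .
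\]
Multiply by $N_T$, apply $E^\om$ and let $T\to\infty$. This identifies the derivative with $D$. It remains to differentiate the Cameron--Martin formula
\[
\EE[u(\om+\ep\mathbf g)^n]=\EE\big[u^n\exp(\ep Z-\ep^2\|Z\|^2/2)\big]
\]
at $\ep=0$.
\end{proof}

As $\la\to0$ we can control only the gradients of the resolvents. This motivates the following notion.

\begin{definition}
For $h\in L^2$, let $\cS(p,h)$ be the set of $\Phi\in L^2(\Omega;\mathbb C^d)$ such that almost surely, in distributions on $\R^{1+d}$, the field $\Phi^p$ is curl-free in $x$ and
\begin{equation}\label{grad}
\partial_t\Phi^p+\nabla\big(\dv\Phi^p+V\cdot\Phi^p+h^p\big)=0 .
\end{equation}
\end{definition}

By Lemma \ref{Lres}, if $u=G_\la^ph$ then $\nabla_\xi u\in\cS(p,h-\la u)$.

\begin{lemma}\label{Lstab}
{\rm(a)} Suppose that $p_n\to p$, and that $h_n\to h$ and $\Phi_n\to\Phi$ weakly in $L^2$. If $\Phi_n\in\cS(p_n,h_n)$, then $\Phi\in\cS(p,h)$.

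{\rm(b)} If $\|h\|_{-1,\xi}<\infty$, then $\nabla_\xi G_\la^ph$ has a weak limit point $\Phi$ as $\la\to0$. Every such point satisfies $\Phi\in\cS(p,h)$ and $\|\Phi\|\le\|h\|_{-1,\xi}$.
\end{lemma}

\begin{proof}
(a) Test the equations against $\varphi\in C_c^\infty$, multiply by a bounded variable $H$, and take expectations. After a shift, each term is the expectation of $h_n$, or of a component of $\Phi_n$, multiplied by
\[
V'\int\varphi'(z)e_{p_n}(z)H\circ\theta_{-z}\,dz .
\]
Here $V'\in\{1,V_1,\dots,V_d\}$ and $\varphi'$ is a derivative of $\varphi$. This factor converges strongly in $L^2$, so we may pass to the limit. A countable dense set of test functions completes the proof.

(b) This follows from (a), since \eqref{energy} bounds the gradients and gives $\la G_\la^ph\to0$ in $L^2$.
\end{proof}

\section{Necessary Condition}\label{S3}

This section proves part (ii) of Theorems \ref{T2} and \ref{T1}, in that order. Since $\|X_t\|\le t\|V\|+\sqrt{2dt}$, tightness of $X$ implies tightness of the whole family $X_t/\sqrt t$, $t>0$.

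We begin with an identity for two particles in the same flow. Let $h$ be a constant and $\Phi\in\cS(p,h)$. By \eqref{grad} and the Poincar\'e lemma, almost surely there is a distribution $\psi$ with
\[
\nabla\psi=\Phi^p,\qquad(\partial_t+\Delta+V\cdot\nabla)\psi=-he_p .
\]
Since $\nabla\psi\in L^2_{\rm loc}$ and $V$ is locally H\"older continuous, interior $L^q$ and Schauder estimates show that $\psi\in C^{1,2}$. Integrating $\Phi^p$ along a segment and using \eqref{curl}, we get, for $|z|\le r$,
\begin{equation}\label{incr}
\|\psi(t,x+z)-\psi(t,x)\|^2\le\varpi(r)^2:=\int\min\Big\{r^2,\frac4{|k+\xi|^2}\Big\}\nu_\Phi(dk).
\end{equation}
Clearly $\varpi(r)\le r\|\Phi\|$. If $\xi\ne0$ or $\EE\Phi=0$, then $\varpi(r)=o(r)$ as $r\to\infty$, by \eqref{atoms}.

Let $X'$ solve \eqref{sde} in the same flow, with $X'_0=y$ and an independent Brownian motion $B'$. Its environment process $\om'_t$ has the same law as $\om_t$, and $X'-y$ has the same $\bP$-law as $X$. By It\^o's formula,
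\begin{equation}\label{two}
\psi(t,X_t)-\psi(t,X'_t)=\psi(0,0)-\psi(0,y)+N_t-hI_t,
\end{equation}
where
\begin{align*}
N_t&=\sqrt2\int_0^t\Phi^p(s,X_s)\cdot dB_s-\sqrt2\int_0^t\Phi^p(s,X'_s)\cdot dB'_s,\\
I_t&=\int_0^t\big(e_p(s,X_s)-e_p(s,X'_s)\big)ds .
\end{align*}
Stationarity gives $\|N_t\|^2=4t\|\Phi\|^2$. The two particles are independent given $\om$, so Lemma \ref{Lnash} and \eqref{incr} give
\begin{equation}\label{end}
\bE\big[|\psi(t,X_t)-\psi(t,X_t')|^2;\ |X_t|\le r,\ |X'_t|\le r\big]\le C(r^2/t)^d\varpi(2r)^2 .
\end{equation}
The advantage of using two particles is that only spatial increments of $\psi$ appear.

\begin{lemma}\label{Lliou}
Suppose that $X$ is tight. If $\Phi\in\cS(p,0)$, and either $\xi\ne0$ or $\EE\Phi=0$, then $\Phi=0$.
\end{lemma}

\begin{proof}
Take $y=0$ in \eqref{two} and $r=K\sqrt t$ in \eqref{end}. Let $t\to\infty$ and then $K\to\infty$. It follows that $N_t/\sqrt t\to0$ in probability.

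The sum of the brackets of the real and imaginary parts of $N$ is
\[
A_t=2\int_0^t\big(|\Phi(\om_s)|^2+|\Phi(\om'_s)|^2\big)ds .
\]
By ergodicity, $A_t/t\to a:=4\|\Phi\|^2$ almost surely. Suppose that $a>0$, and let $\sigma$ be the minimum of $t$ and the first time at which $A$ reaches $2at$. Then $\bP(\sigma<t)\to0$, so $N_\sigma/\sqrt t\to0$ in probability. The Burkholder--Davis--Gundy inequality gives $\bE|N_\sigma|^4\le Ca^2t^2$, so the convergence also holds in $L^2$. But $\bE|N_\sigma|^2/t=\bE\min\{A_t/t,2a\}\to a$, a contradiction.
\end{proof}

\begin{lemma}\label{Llow}
Suppose that $X$ is tight. There is $c_0>0$ such that, whenever $\xi\ne0$ and $|\tau|\le|\xi|^2$, the set $\cS(p,1)$ has exactly one element $\Phi$, and
\[
|\EE\Phi|\ge c_0/|\xi| .
\]
\end{lemma}

\begin{proof}
Since $\|1\|_{-1,\xi}=1/|\xi|$, existence follows from Lemma \ref{Lstab}(b), and uniqueness from Lemma \ref{Lliou}. For $w=G^p_\la1$, \eqref{energy} gives
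\[
\|\nabla_\xi w\|^2\le|\EE w|=|\EE\nabla_\xi w|/|\xi| .
\]
In the weak limit this becomes $|\EE\Phi|\ge|\xi|\,\|\Phi\|^2$. It therefore suffices to show that $\|\Phi\|\ge c/|\xi|$.

By tightness, choose $\delta>0$, independent of $p$, such that
\[
\delta+\sup_{s>0}\bE\min\big\{2,\sqrt{\delta/s}\,|X_s|\big\}\le\tfrac1{20}.
\]
Take $t=\delta/|\xi|^2$ and $y=\pi\xi/|\xi|^2$, so that $e_p(0,y)=-1$. For $s\le t$,
\[
\bE|e_p(s,X_s)-1|\le\tfrac1{20},\qquad\bE|e_p(s,X'_s)+1|\le\tfrac1{20}.
\]
Thus $\bE|I_t-2t|\le t/10$, and $\bP(|I_t|<t)\le1/10$. Each of the events $\{|\xi||X_t|>1\}$ and $\{|\xi||X'_t-y|>1\}$ has probability at most $1/20$. So with probability at least $4/5$ we have $|I_t|\ge t$ and $|X_t|,|X_t'|\le5/|\xi|$. Take $L^2$ norms in \eqref{two} on this event, and use \eqref{incr} and \eqref{end}. We obtain
\[
\sqrt{4/5}\,\frac{\delta}{|\xi|^2}\le\big(C\delta^{-d/2}+\pi+2\sqrt\delta\big)\frac{\|\Phi\|}{|\xi|},
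\]
which is the required bound.
\end{proof}

We next construct gradients of harmonic coordinates from plane waves. Let $\la_n\to0$ and $\zeta\in\R^d\setminus\{0\}$. Set
\[
\eta_n=\sqrt{\la_n}\,\zeta,\qquad q_n=(0,\eta_n),\qquad f_n=\la_nG^{q_n}_{\la_n}1 .
\]
Then $|f_n|\le1$ and
\begin{equation}\label{char}
\EE f_n=\int_0^\infty e^{-s}\,\bE\exp\big(i\sqrt{\la_n}\,\zeta\cdot X_{s/\la_n}\big)\,ds .
\end{equation}

\begin{lemma}\label{Lbloch}
Suppose that $\inf_n|\EE f_n|>0$. Put $v_n=f_n/(i|\eta_n|\EE f_n)$ and $\Psi_n=\nabla_{\eta_n}v_n$. Then $\Psi_n$ is bounded in $L^2$, and a subsequence converges weakly to a curl-free field $\Psi$ with $\EE\Psi=\zeta/|\zeta|$. If $V$ is steady, then in distributions
\begin{equation}\label{harm}
\dv\Psi+V\cdot\Psi=0 .
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{energy}, $\|\nabla_{\eta_n}f_n\|^2\le\la_n$, so $\Psi_n$ is bounded. Also $\EE\Psi_n=i\eta_n\EE v_n=\zeta/|\zeta|$. We have $v_n=G^{q_n}_{\la_n}h_n$ for a constant $h_n$, and $|h_n|+\la_n|v_n|\le C\sqrt{\la_n}$. By Lemma \ref{Lstab}(a), every weak limit belongs to $\cS(0,0)$ and so is curl-free. If $V$ is steady, then $v_n^{q_n}$ does not depend on $t$, and
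\[
\dv\Psi_n^{q_n}+V\cdot\Psi_n^{q_n}=(\la_nv_n-h_n)^{q_n}.
\]
The argument of Lemma \ref{Lstab}(a) gives \eqref{harm}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(ii)]
Fix $j\in\{1,\dots,d\}$ and let $\zeta$ be a small positive multiple of the coordinate vector $\be_j$. By tightness and \eqref{char}, we can arrange that $|\EE f_n|\ge1/2$ for all $n$. Pass to the subsequence of Lemma \ref{Lbloch}. Then $\Psi_n\to\be_j+\Theta_j$ weakly, with $\Theta_j\in\cG$.

\emph{Step 1: the first chaos of $\Psi_n$.}
Write $V(t,x)=\int e_p(t,x)\widehat V(dp)$. Let $\gamma(p)\in[1/d,1]$ be the largest eigenvalue of $\Gamma(p)$, and let $\mathbf n(p)$ be a measurable choice of unit eigenvector. Put $b=\sqrt\gamma\,\mathbf n$, so that
\begin{equation}\label{b}
1/d\le|b(p)|^2\le1,\qquad b(p)\cdot\xi=0 .
\end{equation}
For compactly supported $a\in L^2(\mu)$, let $Z_a=\int a\gamma^{-1/2}\,\bar{\mathbf n}\cdot\widehat V(dp)$. Then
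\[
\|Z_a\|=\|a\|_{L^2(\mu)},\qquad\nabla Z_a=Z_{i\xi a},\qquad
\EE[\bar Z_aV(t,x)]=\int e_p(t,x)\,\bar ab\,d\mu .
\]
Set
\[
Y_n(p)=G^{p+q_n}_{\la_n}\big(b(p)\cdot\Psi_n\big),\qquad\Phi_n(p)=\nabla_{\xi+\eta_n}Y_n(p).
\]
Apply Lemma \ref{Libp} to $u=v_n$ with exponent one, a case which extends to complex $Z$ by linearity. Since $h_n$ is constant, Fubini's theorem gives $\EE[\bar Z_av_n]=\int\bar a(p)\EE Y_n(p)\,\mu(dp)$. Moving the gradient onto $Z_a$, we find
\[
\EE[\bar Z_a\Psi_n]=\int\bar a(p)\,i(\xi+\eta_n)\EE Y_n(p)\,\mu(dp)=\int\bar a(p)\,\EE\Phi_n(p)\,\mu(dp).
\]
Taking the supremum over $a$ in each component yields
\begin{equation}\label{bessel}
\int|\EE\Phi_n(p)|^2\mu(dp)\le\|\Psi_n\|^2\le C .
\end{equation}

\emph{Step 2: the limit at a fixed frequency.}
Fix $p$ with $\xi\ne0$; this excludes only a $\mu$-null set. By \eqref{b}, $|b\cdot l|\le\min\{|l|,|l+\xi|\}$ for all $l\in\R^d$. Hence
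\begin{equation}\label{key}
\frac{|b\cdot l|^2}{|l|^2|l+\xi|^2}\le\frac1{\max\{|l|,|l+\xi|\}^2}\le\min\Big\{\frac1{|l|^2},\frac4{|\xi|^2}\Big\}.
\end{equation}
With $l=k+\eta_n$ we have $\nu_{b\cdot\Psi_n}=|b\cdot l|^2\nu_{v_n}$ and $\nu_{\Psi_n}=|l|^2\nu_{v_n}$. So \eqref{energy} and \eqref{key} give
\[
\la_n\|Y_n(p)\|^2+\|\Phi_n(p)\|^2\le\|b\cdot\Psi_n\|^2_{-1,\xi+\eta_n}\le C/|\xi|^2 .
\]
By Lemma \ref{Lstab}(a), every weak limit point of $\Phi_n(p)$ lies in $\cS(p,b_j+b\cdot\Theta_j)$. By Lemma \ref{Lliou} this set has at most one element. Hence the whole sequence converges weakly to that element, which we call $\Phi^{(j)}(p)$. Fatou's lemma and \eqref{bessel} give
\begin{equation}\label{fatou}
\sum_{j=1}^d\int|\EE\Phi^{(j)}(p)|^2\mu(dp)<\infty .
\end{equation}

\emph{Step 3: the lower bound.}
By \eqref{curl} and \eqref{key} with $l=k$,
\[
|\xi|^2\|b\cdot\Theta_j\|^2_{-1,\xi}\le\ep_j(|\xi|)^2:=\int\min\Big\{\frac{|\xi|^2}{|k|^2},4\Big\}\nu_{\Theta_j}(dk).
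\]
Since $\nu_{\Theta_j}(\{0\})=0$, we have $\ep_j(r)\to0$ as $r\to0$.

Now let $|\tau|\le|\xi|^2$, and let $\Phi$ be as in Lemma \ref{Llow}. Lemma \ref{Lstab}(b) provides $\Phi'\in\cS(p,b\cdot\Theta_j)$ with $\|\Phi'\|\le\ep_j(|\xi|)/|\xi|$. By uniqueness, $\Phi^{(j)}(p)=b_j\Phi+\Phi'$. Therefore
\[
|\EE\Phi^{(j)}(p)|\ge\frac{c_0|b_j(p)|-\ep_j(|\xi|)}{|\xi|}.
\]
By \eqref{b}, for each $p$ some $j$ satisfies $|b_j(p)|\ge1/d$. So there is $r_0>0$ such that
\[
\sum_j|\EE\Phi^{(j)}(p)|^2\ge\frac{c_0^2}{4d^2|\xi|^2}\qquad\text{for }0<|\xi|\le r_0,\quad|\tau|\le|\xi|^2 .
\]
Since $\mu$ is finite, \eqref{slow} now follows from \eqref{fatou}.
\end{proof}

For steady flows, the existence of harmonic coordinates implies tightness. This allows us to strengthen the conclusion.

\begin{lemma}\label{Ltight}
Let $V$ be steady. Suppose that \eqref{harm} has $d$ curl-free solutions in $L^2$ whose means form a basis of $\R^d$. Then $X$ is tight.
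\end{lemma}

\begin{proof}
Taking real parts and linear combinations, we obtain real solutions $\be_j+\Theta_j$ with $\Theta_j\in\cG$. Let $\chi_j(x)$ be the primitive of $\Theta_j\circ\theta_{0,x}$ with $\chi_j(0)=0$. It is $C^2$ by elliptic regularity. Then $M_t=X_t+\chi(X_t)$ is a martingale, and $\bE|M_t|^2=Ct$.

Given $\ep>0$, choose a smooth vector $F$ such that $\Theta'=\Theta-\nabla F$ satisfies $\|\Theta'\|\le\ep$. Let $H$ be the supremum, over balls centered at the origin, of the average of $|\Theta'|\circ\theta_{0,x}$. Wiener's ergodic maximal inequality \cite{Wie} gives $\|H\|\le C_d\ep$. Every $C^1$ function $g$ satisfies
\[
|g(x)-g(0)|\le C_d|x|\big(\mathcal M|\nabla g|(0)+\mathcal M|\nabla g|(x)\big),
\]
where $\mathcal M$ is the Hardy--Littlewood maximal operator \cite{Haj}. Apply this to $g(x)=\chi(x)-F\circ\theta_{0,x}$. We get
\[
|X_t|\le|M_t|+2\|F\|_\infty+C_d|X_t|\big(H(\om_0)+H(\om_t)\big).
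\]
By stationarity, the coefficient of $|X_t|$ on the right exceeds $1/2$ with probability at most $C_d\ep^2$. Outside this event, $|X_t|\le2|M_t|+4\|F\|_\infty$. Since $\ep$ is arbitrary, $X$ is tight.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
For a steady flow, \eqref{slow} says that $\Pe<\infty$. By Theorem \ref{T2}(ii), it is enough to verify the hypothesis of Lemma \ref{Ltight} whenever \eqref{super1} or \eqref{super2} fails.

Suppose that $\bE|X_{t_n}|^2\le Ct_n$ along a sequence $t_n\to\infty$. As in Lemma \ref{Lres}, $w(s,x)=E_x^\om[\be_j\cdot X_s]$ is a classical solution of $\partial_sw=\Delta w+V\cdot\nabla w$. The field $w(s,x)-x_j$ is stationary in $x$. Put $\Xi_s=\nabla w(s,0)$. It\^o's formula for the martingale $w(t-s,X_s)$ and stationarity give
\[
2\int_0^t\|\Xi_s\|^2ds\le\bE|X_t|^2 .
\]
Thus the curl-free fields $\Psi_n=t_n^{-1}\int_0^{t_n}\Xi_s\,ds$ are bounded in $L^2$ and have mean $\be_j$. Integrating the equation for $w$ in $s$ gives
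\[
\dv\Psi_n+V\cdot\Psi_n=t_n^{-1}E^\om[\be_j\cdot X_{t_n}],
\]
and the right side tends to zero in $L^2$. A weak limit of $\Psi_n$ solves \eqref{harm} and has mean $\be_j$.

Suppose instead that the averages in \eqref{super2} stay above a positive constant along $T_n\to\infty$. Let $\la_n=1/T_n$, and let $S_n$ be an independent exponential time of mean $T_n$. Then $\bP(\sqrt{\la_n}|X_{S_n}|\le K)\ge c$. The right side of \eqref{char} is the characteristic function $\phi_n(\zeta)$ of $\sqrt{\la_n}X_{S_n}$. Its integral against the standard Gaussian measure equals $\bE\exp(-\la_n|X_{S_n}|^2/2)\ge ce^{-K^2/2}$. By the reverse Fatou lemma, $\limsup_n|\phi_n(\zeta)|>0$ on a set of positive Lebesgue measure. This set contains a basis of $\R^d$. Apply Lemma \ref{Lbloch} to each basis vector along a suitable subsequence.
\end{proof}

\section{Sufficient Condition}\label{S4}

We now prove Theorem \ref{T2}(i), which contains Theorem \ref{T1}(i), and then deduce Theorem \ref{T2}(iii). Until that last proof we assume the hypotheses of Theorem \ref{T2}(i), and all random variables are real. Put
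\[
\cE_\la(u):=\la\|u\|^2+\|\nabla u\|^2,\qquad[h]:=\sup_{\la>0}\cE_\la(G_\la h)^{1/2}.
\]
Then $[\,\cdot\,]$ satisfies the triangle inequality, and $[h]\le\|h\|_{-1}$ by \eqref{energy}. Fix a smooth compactly supported probability density $\varphi$ on $\R^d$. For $\ell\ge0$ set
\[
W_{j,\ell}:=\int\varphi(y)W_j(0,\ell y)\,dy,
\]
so that $W_{j,0}=W_j$.

\begin{lemma}\label{Lapriori}
We have $[V_j]<\infty$, $\sup_{\la>0}\la\|G_\la V_j\|_4^2<\infty$, and $\lim_{\ell\to\infty}[W_{j,\ell}]=0$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{Libp} with $p=0$ and $Z=h=W_{j,\ell}$. Since $U$ and $W$ are independent, both $|g(t,x)|$ and $|c(t,x)|$ are bounded by
\[
\kappa_\ell(t):=\min\Big\{\sup_x|R_2(t,x)|,\ \|W_{j,\ell}\|\,\|W\|\Big\}.
\]
By \eqref{taylor}, $A_\ell:=\int_0^\infty\kappa_\ell(t)\,dt$ is finite. Since $m(\{0\})=0$, we have $\|W_{j,\ell}\|\to0$ as $\ell\to\infty$. So $A_\ell\to0$ by dominated convergence.

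Let $u=G_\la W_{j,\ell}$. Stationarity of $\om_s$ gives $\|D\|\le A_\ell(1+\|\nabla u\|)$. By \eqref{energy} and Lemma \ref{Libp} with $n=1$,
\[
\cE_\la(u)=\EE D\le A_\ell\big(1+\cE_\la(u)^{1/2}\big).
\]
Hence $[W_{j,\ell}]^2\le2A_\ell+A_\ell^2$. Together with $[U_j]\le\|U_j\|_{-1}<\infty$, this proves the first and third assertions. By \eqref{energy4} and Lemma \ref{Libp} with $n=3$,
\[
\la\|u\|_4^4\le3\|u\|_4^2\|D\| .
\]
For $\ell=0$ this gives $\la\|G_\la W_j\|_4^2\le3A_0(1+[W_j])$.

Finally, let $u=G_\la U_j$. Since $\|U_j\|_{-1}<\infty$, we can write $U_j=\dv\sigma$ with $\sigma$ in the first chaos, and so $\sigma\in L^4$. Integration by parts gives
\[
\EE[U_ju^3]=-3\EE[u^2\sigma\cdot\nabla u]\le3\EE[u^2|\nabla u|^2]+\tfrac34\|\sigma\|_4^2\|u\|_4^2 .
\]
It is justified by replacing $u^3$ with $\int_0^u3\min\{s^2,N\}\,ds$ and letting $N\to\infty$, because $u\nabla u$ and $u\sigma$ are in $L^2$. Now \eqref{energy4} gives $\la\|u\|_4^2\le\frac34\|\sigma\|_4^2$.
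\end{proof}

With $u=G_{1/t}V_j$, formula \eqref{ito} reads
\begin{equation}\label{dec}
\be_j\cdot X_t=\sqrt2\int_0^t\big(\be_j+\nabla u(\om_s)\big)\cdot dB_s+u(\om_0)-u(\om_t)+\frac1t\int_0^tu(\om_s)\,ds .
\end{equation}
Write $\bar X_t(\om):=E^\om X_t$. Lemma \ref{Lapriori} and \eqref{dec} give
\begin{equation}\label{moments}
\|X_t\|+\|\bar X_t\|_4\le C\sqrt t\qquad\text{for all }t>0 .
\end{equation}
In particular, $X$ is tight. The reversed field $V^*(t,x):=-V(-t,x)$ satisfies the same hypotheses as $V$, so its tracer is tight too.

\begin{lemma}\label{LKV}
As $\la\to0$, we have $\la\|G_\la V_j\|^2\to0$, and $\nabla G_\la V_j$ converges strongly in $L^2$ to some $\Theta_j\in\cG$.
\end{lemma}

\begin{proof}
Call $h\in L^2$ \emph{good} if $\la\|G_\la h\|^2\to0$ and $\nabla G_\la h$ converges in $L^2$. The good variables form a linear space, which is closed under limits in $[\,\cdot\,]$.

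Let $f$ be smooth, and put $Lf=\partial_tf+\Delta f+V\cdot\nabla f$. It\^o's formula gives $G_\la(-Lf)=f-\la G_\la f$, and \eqref{energy} gives $\cE_\la(\la G_\la f)\le\la\|f\|^2$. So $Lf$ is good.

If $f=\dv F$ for a smooth vector $F$, then
\[
Lf=\dv J(F),\qquad J(F):=\partial_tF+\nabla\dv F+V\dv F .
\]
Suppose that $\Phi\in\cG$ is orthogonal to every $J(F)$. Take $F=\int\vartheta(z)H\circ\theta_{-z}\,dz$, with $\vartheta$ a vector test function and $H$ bounded. We find that almost surely
\[
-\partial_t\Phi+\nabla(\dv\Phi-V\cdot\Phi)=0
\]
in distributions. After reversing time, this is \eqref{grad} for $V^*$, with $p=0$ and $h=0$. Lemma \ref{Lliou}, applied to $V^*$, gives $\Phi=0$.

Let $\Pi$ be the orthogonal projection on $\cG$. We have shown that the fields $\Pi J(F)$ are dense in $\cG$. By the spectral theorem, every $h\in L^2$ with $\|h\|_{-1}<\infty$ equals $\dv\sigma$ for some $\sigma\in\cG$, and then
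\[
[h-Lf]\le\|h-Lf\|_{-1}=\|\sigma-\Pi J(F)\| .
\]
Hence every such $h$ is good.

This applies to $U_j$. It also applies to $W_j-W_{j,\ell}$, since $|1-\widehat\varphi(\ell\xi)|\le C\ell|\xi|$. Thus $V_j-W_{j,\ell}$ is good for every $\ell$. Since $[W_{j,\ell}]\to0$, the variable $V_j$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(i)]
Define a martingale $M$ and a remainder $Q$ by
\[
\be_j\cdot M_t=\sqrt2\int_0^t\big(\be_j+\Theta_j(\om_s)\big)\cdot dB_s,\qquad Q_t=X_t-M_t .
\]
By ergodicity, $\langle M\rangle_t/t$ converges almost surely to the matrix
\[
\mathbf a_{jk}=2\delta_{jk}+2\EE[\Theta_j\cdot\Theta_k],
\]
which is positive definite. The central limit theorem for continuous martingales shows that, for almost every $\om$, the process $\ep M_{t/\ep^2}$ converges in $P^\om$-law to a Brownian motion with covariance $\mathbf a$.

By \eqref{dec} and Lemma \ref{LKV}, $\|Q_t\|=o(\sqrt t)$. Hence $t^{-1}\bE[X_tX_t^T]\to\mathbf a$. Since $\bar X_t=E^\om Q_t$, we also have $\|\bar X_t\|=o(\sqrt t)$. It remains to prove that
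\begin{equation}\label{max}
\Big\|\sup_{s\le T}|Q_s|\Big\|=o(\sqrt T).
\end{equation}

We use a dyadic argument related to the maximal inequality of \cite{PU}. Let $\cF_s$ be generated by $\om$ and the path up to time $s$. The Markov property gives $\bE[Q_{a+l}-Q_a\mid\cF_a]=\bar X_l(\om_a)$. If $s/T$ is a dyadic rational, then $[s,T]$ is a union of nonoverlapping dyadic subintervals of $[0,T]$, at most one of each length. Therefore
\[
|Q_s|\le\bE\big[|Q_T|+Z_T\mid\cF_s\big],\qquad
Z_T:=\sum_{k\ge0}\max_{0\le i<2^k}\big|\bar X_{T2^{-k}}(\om_{iT2^{-k}})\big| .
\]
By stationarity and \eqref{moments},
\[
\frac{\|Z_T\|}{\sqrt T}\le\sum_{k\ge0}\min\bigg\{\frac{\|\bar X_{T2^{-k}}\|}{\sqrt{T2^{-k}}},\ C2^{-k/4}\bigg\}.
\]
The right side tends to zero by dominated convergence. Doob's inequality and the continuity of $Q$ now give \eqref{max}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}(iii)]
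A diffusive tracer satisfies $\sup_{t\ge1}t^{-1}\bE|X_t|^2<\infty$, and this bound implies tightness. In view of parts (i) and (ii), it suffices to show that \eqref{slow} implies $\cK<\infty$, and that $\cK<\infty$ yields the decomposition in (i). Write $\mu(dp)=\sigma_\xi(d\tau)m(d\xi)$ and $a=|\xi|^2$. The Fourier transform of $\sigma_\xi$ is $\tr r_\xi$.

Assume (M) first. The function $\Lambda(\tau)=\max\{1-|\tau|/a,0\}$ has a nonnegative Fourier transform, and $\tr r_\xi\ge0$. So for every $\tau_0$,
\[
\sigma_\xi\big([\tau_0-\tfrac a2,\tau_0+\tfrac a2]\big)\le2\int\Lambda(\tau-\tau_0)\sigma_\xi(d\tau)\le2\int\Lambda\,d\sigma_\xi\le2\sigma_\xi([-a,a]).
\]
Summing over $\tau_0\in a\mathbb Z$ gives
\[
\int\frac a{\tau^2+a^2}\,\sigma_\xi(d\tau)\le\frac Ca\,\sigma_\xi([-a,a]).
\]
Thus \eqref{slow} implies $\cK<\infty$.

Suppose now that $\cK<\infty$. Let $R_1$ have matrix spectral measure $a^2(\tau^2+a^2)^{-1}\Gamma\,d\mu$, and let $R_2=R-R_1$. Both are covariance functions, and the P\'eclet integral of $R_1$ equals $\cK$. Moreover,
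\[
R_2(t,x)=\int e^{i\xi\cdot x}(r_\xi-r_\xi*k_a)(t)\,m(d\xi),\qquad k_a(t)=\tfrac a2e^{-a|t|}.
\]
By (M), $r_\xi(t)=\int1_{(-T,T)}(t)\,N_\xi(dT)$ for a nonnegative matrix measure $N_\xi$ on $(0,\infty]$. For every $T\in(0,\infty]$,
\[
\big\|1_{(-T,T)}-1_{(-T,T)}*k_a\big\|_{L^1(\R)}\le\min\{4T,2/a\}\le8\int_0^Te^{-at}dt .
\]
Integrating against $\tr N_\xi(dT)\,m(d\xi)$, we obtain
\[
\int_0^\infty\sup_x|R_2(t,x)|\,dt\le8\int\!\!\int_0^\infty e^{-at}\tr r_\xi(t)\,dt\,m(d\xi)=8\cK .
\]
This is \eqref{taylor}.

Assume (S) instead. The spectral density of $\phi$ is bounded, continuous and positive at the origin. Hence
\[
\frac c{\varrho(\xi)+a}\le\frac{\sigma_\xi([-a,a])}{2a}\le\int\frac a{\tau^2+a^2}\,\sigma_\xi(d\tau)\le\frac C{\varrho(\xi)+a}.
\]
So \eqref{slow} and $\cK<\infty$ are both equivalent to $\int(\varrho(\xi)+|\xi|^2)^{-1}m(d\xi)<\infty$. In that case let $R_1$ consist of the modes with $\varrho(\xi)\le|\xi|^2$, and $R_2$ of the others. The P\'eclet integral of $R_1$ is finite, and
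\[
\int_0^\infty\sup_x|R_2(t,x)|\,dt\le\|\phi\|_{L^1}\int_{\{\varrho(\xi)>|\xi|^2\}}\frac{m(d\xi)}{\varrho(\xi)}<\infty .
\]
This completes the proof.
\end{proof}

\end{document}
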